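\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\wt}{\widetilde}
\newcommand{\BBox}{\hfill$\blacksquare$\medskip}
\newcommand{\term}[1]{{\itshape\bfseries #1}}
\newtheorem{thm}{Theorem}
\newtheorem{dfn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}

\title{Nonlinear hyperbolic equations with rough data:\\
wave maps, $K$--surfaces\\ and their discretizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

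\begin{document}
\maketitle

\begin{abstract}
The Cauchy and Goursat problems for a class of nonlinear hyperbolic systems in
two variables are solved for data of any H\"older exponent $\alpha>0$, the data
being regarded as rough paths. It follows that the wave map equation in
dimension $1+1$ is well posed in this sense, locally for every compact
Riemannian target, and globally for every symmetric space which is compact or of
noncompact type. The deterministic theory in H\"older spaces was previously
confined to $\alpha>1/2$. We show that discrete surfaces of constant negative
Gaussian curvature ($K$--surfaces) converge under equally weak assumptions. As
applications we obtain global wave maps with fractional Brownian data of any
Hurst index above $1/4$, a necessary and sufficient condition for the
convergence of discrete $K$--surfaces under mesh refinement, and an invariance
principle for random discrete $K$--surfaces.
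\end{abstract}

\section{Introduction}

A surface of constant negative Gaussian curvature is determined by data on two
asymptotic lines, and so is its discrete analog \cite{BP}. Bobenko, Matthes and
Suris \cite{BMS} proved that the discrete surfaces converge to the smooth ones
when the data are smooth. They deduced this from a general theory of the Goursat
problem for systems
\begin{equation}\label{BMSsystem}
\partial_ya=f(a,b),\qquad \partial_xb=g(a,b).
\end{equation}
Thus the classical theory is contained in the limit of the discrete one. It is
natural to ask how large that limit is. A discrete $K$--surface exists for
arbitrarily irregular data. Which sequences of such surfaces converge, and what
does the limit retain of the data?

In analysis this question is known as the low regularity problem for wave maps
in dimension $1+1$. Smooth solutions are global \cite{Gu}, and the problem is
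well posed for absolutely continuous data \cite{KT}. Local well--posedness holds
in $H^s$ for $s>1/2$ \cite{MNT} and in $C^\alpha$ for $\alpha>1/2$ \cite{BLS}.
The scaling--critical H\"older exponent is $0$, but already for $\alpha\le1/2$
the first Picard iterate is unbounded \cite{BLS}. The results below $1/2$ known
to us are probabilistic and concern Brownian data. Bringmann, L\"uhrmann and
Staffilani \cite{BLS} constructed local solutions for compact targets. Bringmann
\cite{B} constructed global solutions for compact Lie groups and proved the
invariance of the Gibbs measure. Brze\'zniak and Jendrej \cite{BJ} studied
discrete wave maps into spheres, which for $S^2$ are the Gauss maps of discrete
$K$--surfaces. They proved convergence for absolutely continuous data, and the
existence of subsequential limits in law for Brownian data.

\medskip
{\bf Example.} The Gauss map $N$ of a $K$--surface $F$ in asymptotic coordinates
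is a wave map into $S^2$, and $F$ is recovered by the Lelieuvre formulas:
\begin{equation}\label{Lel}
N\times\partial_x\partial_yN=0,\qquad
\partial_xF=N\times\partial_xN,\qquad \partial_yF=-N\times\partial_yN.
\end{equation}
The first equation says that $\partial_yN$ is parallel along the $x$--lines.
Suppose that $N(x,0)$ runs around a circle of radius $\nu^{-1/2}$ with frequency
$\nu$. As $\nu\to\infty$, this curve tends to a point in $C^\alpha$ for every
$\alpha<1/2$. Nevertheless it encloses area at a constant rate, and parallel
transport rotates $\partial_yN$ by this area. So the limit of the solutions
depends on more than the limit of the data. Areas, and for rougher data finitely
many higher iterated integrals, have to be counted as part of the data. A path
equipped with these quantities is a rough path in the sense of Lyons \cite{L}.
\medskip

We prove that this additional information is enough, for every $\alpha>0$. No
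randomness is involved. The main results are as follows.
\begin{itemize}
\item For every compact Riemannian target, the wave map near the initial line is
a locally Lipschitz function of its data in the rough path metric (Theorem
\ref{local}). This is a case of a theorem on general systems of the type
(\ref{BMSsystem}) (Theorem \ref{general}).
\item For symmetric targets, among them spheres, hyperbolic spaces and compact
Lie groups, the same holds globally, for data of any size (Theorem
\ref{global}).
\item Discrete wave maps into spheres and discrete $K$--surfaces converge to
these solutions, with an error estimate which is uniform on bounded sets of rough
paths (Theorem \ref{discrete}).
\end{itemize}
The global results use integrability. We do not know whether they hold for
arbitrary compact targets.

The local theory is based on Gubinelli's controlled paths \cite{Gub}, written in
the algebraic form used in \cite{H}. Functions controlled in two variables appear
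in \cite{CG,GH,CP}. A linear Goursat problem driven by two rough paths is studied
in \cite{S}, and nonlinear ones driven by semimartingales in \cite{N}. We iterate
the one--variable construction so as to obtain a Banach algebra which admits
integration in both variables and restriction to the diagonal. The global theory
is based on the nonlinear d'Alembert formula of Krichever \cite{Kr}, developed in
\cite{To,TU} and, for discrete $K$--surfaces, in \cite{Ko}. The global existence
of the factorization in this formula is due to Brander \cite{Br}; we include a
proof by a vanishing lemma of the type found in \cite{Z}. Our observation is that
the formula is uniformly stable on bounded sets of rough paths.

The paper is arranged as follows. Sect.~\ref{Sgen} treats general hyperbolic
systems, and Sect.~\ref{Sloc} applies the result to wave maps. The global theory
is developed in Sect.~\ref{Sglob}, and the approximation theorem is proved in
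Sect.~\ref{Sdisc}. In Sect.~\ref{Srand} we consider random data and show that the
iterated integrals cannot be dispensed with. Three technical lemmas are proved in
the Appendix (Sect.~\ref{Sapp}).

\section{Hyperbolic systems driven by rough paths}\label{Sgen}

Fix $\alpha\in(0,1)$ and let $m$ be the integer part of $1/\alpha$, so that
$(m+1)\alpha>1$. We work on $I=[0,1]$; any other compact interval is reduced to
this one by an affine change of the variable. For a Lipschitz path
$Z:I\to\R^d$ and a word $w$ of length $|w|$ in the letters $\mu=1,\ldots,d$, the
iterated integrals are defined by
\[
Z^\emptyset_{s,t}=1,\qquad Z^{w\mu}_{s,t}=\int_s^tZ^w_{s,r}\,dZ^\mu(r).
\]
They satisfy Chen's identity and the shuffle identity:
\begin{equation}\label{Chen}
Z^w_{s,t}=\sum_{w=uv}Z^u_{s,r}Z^v_{r,t},\qquad
Z^u_{s,t}Z^v_{s,t}=Z^{u\cdot v}_{s,t}.
\end{equation}
Here $uv$ is the concatenation of two words, and $u\cdot v$ is the sum of their
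shuffles. With suprema over $s<t$ and $1\le|w|\le m$, set
\[
\|Z\|_\alpha=\sup\frac{|Z^w_{s,t}|^{1/|w|}}{(t-s)^\alpha},\qquad
\varrho_\alpha(Z,\wt Z)=\sup\frac{|Z^w_{s,t}-\wt Z^w_{s,t}|}{(t-s)^{\alpha|w|}}.
\]

\begin{dfn}
The space $\cR^\alpha$ of (geometric) \term{rough paths} is the completion, with
respect to $\varrho_\alpha$, of the set of Lipschitz paths with $Z(0)=0$.
\end{dfn}
Smooth paths are dense in $\cR^\alpha$, and $\|\cdot\|_\alpha$ extends to it by
continuity. For $\alpha>1/2$ the metric $\varrho_\alpha$ is the usual H\"older
distance. See \cite{FV} for these facts.

\begin{dfn}
A \term{hyperbolic system driven by $Z$} is a system
\begin{equation}\label{system}
\partial_ya=\sum_\mu f_\mu(a,b)\,\dot Z^\mu(y),\qquad
\partial_xb=\sum_\mu g_\mu(a,b)\,\dot Z^\mu(x)
\end{equation}
for functions $a,b:I^2\to\R^n$. The \term{Cauchy problem} consists of prescribing
$(a,b)(s,s)=c(s)$, where $c=(c_a,c_b)$ solves
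\begin{equation}\label{diag}
\dot c=\sum_\mu h_\mu(c)\,\dot Z^\mu,\qquad c(0)=c_0 .
\end{equation}
The functions $f_\mu,g_\mu,h_\mu$ are assumed to be smooth and compactly
supported.
\end{dfn}
The \term{Goursat problem} is a special case. Let $Z=(X,Y)$, let the equation for
$a$ involve only $\dot Y$, and the equation for $b$ only $\dot X$. If $X$ is
constant on $[0,\frac12]$ and $Y$ is constant on $[\frac12,1]$, then on the
rectangle $y\le\frac12\le x$ we are prescribing $a(x,\frac12)=c_a(x)$ and
$b(\frac12,y)=c_b(y)$.

\begin{prp}\label{exist}
For Lipschitz $Z$ the Cauchy problem has a unique continuous solution, in the
sense of the integral equations
\begin{equation}\label{integral}
\begin{aligned}
a(x,y)&=c_a(x)+\sum_\mu\int_x^yf_\mu(a,b)(x,\eta)\,dZ^\mu(\eta),\\
b(x,y)&=c_b(y)+\sum_\mu\int_y^xg_\mu(a,b)(\xi,y)\,dZ^\mu(\xi).
\end{aligned}
\end{equation}
\end{prp}
{\bf Proof.} The right--hand sides define a contraction in the supremum norm with
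the weight $e^{-\Lambda|x-y|}$, if $\Lambda$ is large. \BBox

The estimates obtained in this way depend on the length of $Z$. The following
ones do not.

\begin{thm}\label{general}
For every $\rho>0$ there are $\epsilon,C>0$, depending only on $\alpha$, $\rho$
and the functions $f_\mu,g_\mu,h_\mu$, with the following property. If $Z,\wt Z$
are Lipschitz, $\|Z\|_\alpha,\|\wt Z\|_\alpha\le\epsilon$ and
$|c_0|,|\wt c_0|\le\rho$, then the corresponding solutions satisfy
\begin{align}
\|(a,b)-c_0\|_{C^\alpha(I^2)}&\le1,\label{est1}\\
\|(a,b)-(\wt a,\wt b)\|_{C^\alpha(I^2)}&\le
C\big(|c_0-\wt c_0|+\varrho_\alpha(Z,\wt Z)\big).\label{est2}
\end{align}
\end{thm}
{\bf Proof.} We solve both problems at once, treating a pair of numbers as a
single scalar. Let $\epsilon\le1$, to be chosen later, and put
$\delta=|c_0-\wt c_0|+\epsilon^{-m}\varrho_\alpha(Z,\wt Z)$. Assume $\delta>0$;
if $\delta=0$, take any positive number instead. Let $\K=\C\times\C$, with
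componentwise operations and the submultiplicative norm
\[
\|(z,\wt z)\|=\max(|z|,|\wt z|)+|z-\wt z|/\delta .
\]
The pair $\mathsf Z=(Z/\epsilon,\wt Z/\epsilon)$ is a path in $\K^d$. Its
iterated integrals satisfy (\ref{Chen}) and
\begin{equation}\label{Zbound}
\|\mathsf Z^w_{s,t}\|\le2(t-s)^{\alpha|w|},\qquad |w|\le m.
\end{equation}
Only these properties of $\mathsf Z$ will enter the estimates. In particular, all
constants below are independent of $Z$, $\wt Z$, $\epsilon$ and $\delta$.

We consider commutative unital Banach algebras $E$ over $\K$, with an isometric
complex conjugation and with $\|pq\|\le C\|p\|\|q\|$. Call $E$ \term{tame} if
\[
\|e^{ip}\|\le C(1+\|p\|)^C\qquad\mbox{for all real }p\in E.
\]
The algebra $\K$ is tame. Smooth functions operate on a tame algebra by the
Fourier formula: for $f\in C_c^\infty(\R^k)$ and real $p\in E^k$, put
\[
f(p)=\int\widehat f(\xi)\,e^{i\xi\cdot p}\,d\xi .
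\]
This map is bounded and Lipschitz on bounded sets, because $\widehat f$ decays
rapidly and $e^{ip}-e^{iq}=i(p-q)\int_0^1e^{i(q+\theta(p-q))}d\theta$. It
commutes with continuous homomorphisms which preserve the conjugation.

Let $\cS(E)$ be the algebra of sums $p=\sum_{|w|<m}p^ww$ with $p^w\in E$. The
product is the shuffle product, with words of length $\ge m$ discarded. For
$0<\tau\le1$ and $s<t$ define
\[
|p|_\tau=\sum_{|w|<m}\tau^{|w|}\|p^w\|,\qquad
\Gamma_{s,t}\,w=\sum_{w=uv}\mathsf Z^u_{s,t}\,v ,
\]
and extend $\Gamma_{s,t}$ to $\cS(E)$ by $E$--linearity. The space $\cD(E)$ of
\term{controlled functions} consists of the maps $s\mapsto p_s\in\cS(E)$ with
finite norm
\[
\|p\|=\sup_s|p_s|_1+\sup_{s<t}\,\tau^{-m}\,|p_t-\Gamma_{s,t}p_s|_\tau,\qquad
\tau=(t-s)^\alpha .
\]
We call $p^\emptyset_s$ the value of $p$ at $s$. By (\ref{Zbound}),
\begin{equation}\label{Holder}
\|p^\emptyset_t-p^\emptyset_s\|\le C\|p\|(t-s)^\alpha .
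\end{equation}

\begin{lem}\label{Ltame}
If $E$ is tame, then $\cD(E)$ with the pointwise product is a tame algebra.
\end{lem}
\begin{lem}\label{Lint}
There are bounded $\K$--linear operators $J_\mu$ on $\cD(E)$ such that
$(J_\mu p)^\emptyset_t=\int_0^tp^\emptyset_s\,d\mathsf Z^\mu(s)$.
\end{lem}
Now apply the construction twice, and put $\cB=\cD(\cD(\K))$. The variable of the
inner space is called $x$, and that of the outer space $y$. An element $p\in\cB$
has the values $p(x,y)=(p^\emptyset_y)^\emptyset_x\in\K$. By (\ref{Holder}) they
form a function whose $C^\alpha(I^2,\K)$--norm is at most $C\|p\|$.
\begin{lem}\label{Ltrace}
There is a bounded linear operator $\Delta:\cB\to\cD(\K)$ such that the value of
$\Delta p$ at $s$ is $p(s,s)$.
\end{lem}
These lemmas are proved in the Appendix. The operators constructed there map real
elements to real ones.

\medskip
{\bf Proof of Theorem \ref{general}, continued.} By Lemma \ref{Ltame}, $\cD(\K)$
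and $\cB$ are tame. Lemma \ref{Lint} with $E=\cD(\K)$ gives operators $J^y_\mu$
on $\cB$ which integrate in $y$. A bounded $\K$--linear map between coefficient
algebras commutes with $\Gamma_{s,t}$, and so acts boundedly on controlled
functions, coefficient by coefficient. Applying this to $J_\mu$ on $\cD(\K)$, we
obtain operators $J^x_\mu$ on $\cB$ which integrate in $x$. Applying it to the
inclusion of constants $\K\to\cD(\K)$, we obtain a map $\iota_y:\cD(\K)\to\cB$
onto functions of $y$ alone. Finally, let $\iota_x:\cD(\K)\to\cB$ be the
inclusion of the elements which are constant in $y$.

Let $\mathsf c_0=(c_0,\wt c_0)$; its components have norm at most $\rho+1$.
Consider the following equations for real $\mathsf c\in\cD(\K)^{2n}$ and
$\mathsf a,\mathsf b\in\cB^n$:
\begin{align*}
\mathsf c&=\mathsf c_0+\epsilon\sum_\mu J_\mu h_\mu(\mathsf c),\\
\mathsf a&=\iota_x\mathsf c_a+\epsilon\sum_\mu(1-\iota_x\Delta)\,
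 J^y_\mu f_\mu(\mathsf a,\mathsf b),\\
\mathsf b&=\iota_y\mathsf c_b+\epsilon\sum_\mu(1-\iota_y\Delta)\,
 J^x_\mu g_\mu(\mathsf a,\mathsf b).
\end{align*}
All operators here are bounded, and all nonlinearities are bounded and Lipschitz
on bounded sets. For small $\epsilon$, the contraction principle solves the first
equation, and then the other two. The solution satisfies
$\|(\mathsf a,\mathsf b)-\mathsf c_0\|\le C\epsilon$.

Pass to the values. Their first components are continuous and satisfy
(\ref{diag}), (\ref{integral}) for $Z,c_0$, and their second components satisfy
these equations for $\wt Z,\wt c_0$. By Proposition \ref{exist} they are $(a,b)$
and $(\wt a,\wt b)$. The two terms of the norm of $\K$ now give
$\|(a,b)-c_0\|_{C^\alpha}\le C\epsilon$ and
$\|(a,b)-(\wt a,\wt b)\|_{C^\alpha}\le C\delta$. It remains to fix $\epsilon$
small enough. \BBox

\section{Wave maps: local theory}\label{Sloc}

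Let $M$ be a compact Riemannian manifold of dimension $n$, isometrically embedded
in a Euclidean space with the second fundamental form $S$. A \term{wave map}
$\phi:I^2\to M$ is a solution of
\begin{equation}\label{WM}
\partial_x\partial_y\phi=S(\phi)(\partial_x\phi,\partial_y\phi).
\end{equation}
Time is $(x-y)/2$, so that the diagonal is the initial line. Fix a point $o\in M$
and an orthonormal frame at $o$. A smooth path $Z=(X,Y):I\to\R^n\times\R^n$
determines a curve $\phi_0$ starting at $o$, and a parallel frame
$A_0(s):\R^n\to T_{\phi_0(s)}M$ along it, by
\begin{equation}\label{devel}
\dot\phi_0=A_0(\dot X+\dot Y),\qquad \dot A_0=S(\phi_0)(\dot\phi_0,A_0).
\end{equation}
The \term{wave map with data $Z$} is the solution of (\ref{WM}) with
\begin{equation}\label{data}
\phi(s,s)=\phi_0(s),\qquad \partial_x\phi(s,s)=A_0\dot X,\qquad
\partial_y\phi(s,s)=A_0\dot Y.
\end{equation}
It exists and is smooth on $I^2$, for any complete $M$ \cite{Gu}. All smooth
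Cauchy data with $\phi(0,0)=o$ have the form (\ref{data}): the vectors
$\dot X,\dot Y$ are the two null derivatives, written in a parallel frame.

\begin{thm}\label{local}
Let $M$ be compact, $\alpha\in(0,1)$ and $R>0$. There are $T,C>0$ such that the
wave maps with smooth data $\|Z\|_\alpha,\|\wt Z\|_\alpha\le R$ satisfy
\[
\|\phi-\wt\phi\|_{C^\alpha(\Sigma_T)}\le C\varrho_\alpha(Z,\wt Z),\qquad
\Sigma_T=\{(x,y)\in I^2:|x-y|\le T\}.
\]
Consequently, the solution map has a unique continuous extension to
$\{Z\in\cR^\alpha:\|Z\|_\alpha<R\}$, with values in $C^\alpha(\Sigma_T,M)$, and
this extension is Lipschitz.
\end{thm}
{\bf Proof.} Extend $A_0$ from the diagonal by parallel transport, to a frame $A$
along the $y$--lines and to a frame $B$ along the $x$--lines. By (\ref{WM}),
$\partial_x\phi$ is parallel along the $y$--lines and $\partial_y\phi$ along the
$x$--lines. Hence
\begin{align*}
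\partial_y\phi&=B\dot Y(y),&\partial_yA&=S(\phi)(B\dot Y(y),A),\\
\partial_x\phi&=A\dot X(x),&\partial_xB&=S(\phi)(A\dot X(x),B).
\end{align*}
This is a system (\ref{system}) for $a=(\phi,A)$, $b=(\phi,B)$, and (\ref{devel})
has the form (\ref{diag}). The unknowns stay in a fixed compact set, so the
right--hand sides may be extended to compactly supported functions on the ambient
space.

Choose an integer $1/T\ge2$ such that $(2T)^\alpha R\le\epsilon$. After
rescaling, Theorem \ref{general} applies on each interval $[kT,(k+2)T]$. The
difference of the initial values at $kT$ is estimated by induction in $k$. The
squares $[kT,(k+2)T]^2$ cover the convex set $\Sigma_T$, and the estimate
follows. \BBox

{\bf Remark.} The frame $A_0$ may be replaced by any bounded family of maps into
the tangent spaces which is produced by an equation (\ref{diag}). One example is
the orthogonal projection from the ambient space, used in \cite{BLS} to define
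Brownian data.

\section{Global theory for symmetric spaces}\label{Sglob}

Let $M=G/H$ be a Riemannian symmetric space, either compact or of noncompact
type, with the base point $o$ and the Cartan decomposition $\fh\oplus\fp$. We
realize $G$ as a closed set of square matrices in such a way that $H$ is unitary,
and $\fp$ consists of skew--Hermitian matrices in the compact case and of
Hermitian ones in the noncompact case. (Use a faithful unitary representation,
respectively the adjoint one.) We identify $\R^n$ with $\fp$. For a matrix
function of the spectral parameter $\lambda$, put
\[
\gamma^\sharp(\lambda)=\gamma(\pm\bar\lambda)^*,
\]
with the plus sign in the compact case and the minus sign in the noncompact one.
For $r\ge2$, let $\cH_r$ be the Banach algebra of bounded holomorphic matrix
functions on the annulus $1/r<|\lambda|<r$.

Let $\phi$ be the wave map with smooth data $Z=(X,Y)$. Write $\phi=\cF_1\cdot o$,
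where the frame $\cF_1:I^2\to G$ has $\cF_1(0,0)=\one$ and is parallel along the
diagonal and along the $y$--lines. Then
\[
\cF_1^{-1}\partial_x\cF_1=\Omega+P,\qquad \cF_1^{-1}\partial_y\cF_1=Q,\qquad
\Omega\in\fh,\quad P,Q\in\fp,
\]
and on the diagonal $\Omega=0$, $P=\dot X$, $Q=\dot Y$. The wave map equation is
the compatibility condition of the system \cite{P,TU}
\begin{equation}\label{Lax}
\partial_x\cF=\cF(\Omega+\lambda P),\qquad \partial_y\cF=\lambda^{-1}\cF Q,\qquad
\cF(0,0)=\one .
\end{equation}
Its solution $\cF(x,y;\lambda)$ is the \term{extended frame}. It equals $\cF_1$
at $\lambda=1$, and $\cF^\sharp\cF=\one$. The restriction $\Psi(s)=\cF(s,s)$ is
found from the data by solving a linear equation:
\begin{equation}\label{Psi}
\dot\Psi=\Psi\,(\lambda\dot X+\lambda^{-1}\dot Y),\qquad \Psi(0)=\one .
\end{equation}

\begin{thm}\label{global}
Let $M$ be a symmetric space as above, $\alpha\in(0,1)$, $r\ge2$, and let $R>0$
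be arbitrary. There is a constant $C$ such that for smooth data with
$\|Z\|_\alpha,\|\wt Z\|_\alpha\le R$,
\begin{equation}\label{globest}
\|\cF\|_{C^\alpha(I^2,\cH_r)}\le C,\qquad
\|\cF-\wt\cF\|_{C^\alpha(I^2,\cH_r)}\le C\varrho_\alpha(Z,\wt Z).
\end{equation}
Consequently, the solution map $Z\mapsto\phi$ has a unique continuous extension
\[
\cR^\alpha\to C^\alpha(I^2,M),
\]
and this extension is Lipschitz on bounded sets. The same holds for every compact
interval in place of $I$. Data which are rough paths on all compact intervals
thus determine a solution on the whole plane.
\end{thm}
{\bf Proof.} We estimate $\Psi$ first, and then reconstruct $\cF$ from $\Psi$ by
an operation which involves no derivatives.

\begin{lem}\label{LPsi}
For Lipschitz paths with $\|Z\|_\alpha,\|\wt Z\|_\alpha\le R$, the solutions of
(\ref{Psi}) satisfy $\Psi^\sharp\Psi=\one$ and
\[
\|\Psi\|_{C^\alpha(I,\cH_r)}\le C,\qquad
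\|\Psi-\wt\Psi\|_{C^\alpha(I,\cH_r)}\le C\varrho_\alpha(Z,\wt Z).
\]
\end{lem}
{\bf Proof of Lemma \ref{LPsi}.} The coefficient of (\ref{Psi}) changes sign
under $\sharp$, so $\Psi\Psi^\sharp$ is constant. The estimates are a case of
Lyons' continuity theorem \cite{L}, and they also follow from Theorem
\ref{general}. Indeed, take $f=g=0$ and $c=(\Psi,\lambda,\lambda^{-1})$, the last
two components being constant. Solve (\ref{Psi}), starting from $\one$, on an
interval of length $T$ with $T^\alpha R\le\epsilon$. By (\ref{est1}), cutting off
the right--hand side outside a large ball does not change the solution. So
(\ref{est1}), (\ref{est2}) hold uniformly in $\lambda$. On $I$, the function
$\Psi$ is a product of a bounded number of such solutions. \BBox

Let $\cW$ be the Wiener algebra of matrix functions $\sum\gamma_k\lambda^k$ on
the unit circle, with the norm $\sum|\gamma_k|$. Write $\cW=\cW_+\oplus\cW_-$,
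where $\cW_+$ contains the powers $k\ge0$ and $\cW_-$ the powers $k<0$. Let $P_-$
be the projection onto $\cW_-$, and
\[
T_\gamma:\cW_-\to\cW_-,\qquad T_\gamma u=P_-(\gamma u).
\]

\begin{lem}\label{LToep}
If $\gamma\in\cW$ and $\gamma^\sharp\gamma=\one$, then $T_\gamma$ is invertible.
For each $C_0$, the norms $\|T_\gamma^{-1}\|$ are bounded on the set of all such
$\gamma$ with $\|\gamma\|_{\cH_2}\le C_0$.
\end{lem}
{\bf Proof of Lemma \ref{LToep}.} A Toeplitz operator whose symbol is invertible
in $\cW$ is Fredholm, and its index is zero if the determinant of the symbol has
winding number zero \cite{GF}. The functions $\det\gamma$ and
$\det\gamma^\sharp$ have equal winding numbers, and their product is $1$. So
$T_\gamma$ has index zero.

Let $T_\gamma u=0$, that is, $v=\gamma u\in\cW_+$. Then
$v^\sharp v=u^\sharp u$. The involution $\sharp$ preserves both $\cW_+$ and
$\cW_-$, so this function lies in $\cW_+\cap\cW_-=\{0\}$. The function $v$ is
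holomorphic in the unit disc. On the diameter $\lambda=\pm\bar\lambda$ we have
$v^*v=v^\sharp v=0$. Hence $v=0$ and $u=0$, and $T_\gamma$ is invertible.

The set in the second statement is compact in $\cW$, by Montel's theorem and the
Cauchy estimates. The function $\|T_\gamma^{-1}\|$ is continuous on it. \BBox

Thus for each such $\gamma$ there is exactly one $\gamma_-\in\one+\cW_-$ for
which $\gamma_+=\gamma\gamma_-$ lies in $\cW_+$, namely
\begin{equation}\label{gminus}
\gamma_-=\one-T_\gamma^{-1}P_-\gamma .
\end{equation}
For an arbitrary map $\Psi$ with values in $\cH_r$ and $\Psi^\sharp\Psi=\one$, we
define
\begin{equation}\label{dAl}
\cF[\Psi](x,y)=\Psi(x)\gamma_-=\Psi(y)\gamma_+,\qquad
\gamma=\Psi(y)^\sharp\Psi(x).
\end{equation}
The first product is holomorphic for $1<|\lambda|<r$, the second one for
$1/r<|\lambda|<1$, and they agree on the unit circle. So $\cF[\Psi]$ takes values
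in $\cH_r$.

\begin{lem}\label{Lstab}
The map $\Psi\mapsto\cF[\Psi]$ is bounded and Lipschitz on bounded sets, both for
the supremum norms and for the $C^\alpha$--norms of $\cH_r$--valued functions.
\end{lem}
{\bf Proof of Lemma \ref{Lstab}.} By Lemma \ref{LToep}, the operators
$T_\gamma^{-1}$ are uniformly bounded. The identity
\[
T_\gamma^{-1}-T_{\wt\gamma}^{-1}=T_\gamma^{-1}\,T_{\wt\gamma-\gamma}\,
T_{\wt\gamma}^{-1}
\]
gives the Lipschitz estimate for $T_\gamma^{-1}$ in the supremum norm. Applied at
two points $(x,y)$, it shows that $T_\gamma^{-1}$ is bounded in $C^\alpha$ when
$\Psi$ is. The same identity then gives the Lipschitz estimate in $C^\alpha$,
since $C^\alpha$ is an algebra. By (\ref{gminus}), these estimates pass to
$\gamma_\pm\in\cW$. The norm of $\cW$ bounds $\gamma_-$ for $|\lambda|\ge1$ and
$\gamma_+$ for $|\lambda|\le1$, so they pass to (\ref{dAl}). \BBox

{\bf Proof of Theorem \ref{global}, continued.} Integrate (\ref{Lax}) from
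$(x,x)$ to $(x,y)$. We see that $\Psi(x)^{-1}\cF(x,y)$ is an entire function of
$\lambda^{-1}$, equal to $\one$ at $\lambda=\infty$. Integrating from $(y,y)$ to
$(x,y)$, we see that $\Psi(y)^{-1}\cF(x,y)$ is an entire function of $\lambda$.
These two functions are therefore $\gamma_-$ and $\gamma_+$, which means that
\begin{equation}\label{FisF}
\cF=\cF[\Psi].
\end{equation}
Now (\ref{globest}) follows from Lemmas \ref{LPsi} and \ref{Lstab}. The values
$\cF(x,y;1)$ stay in a compact subset of $G$, so the estimates pass to
$\phi=\cF(\,\cdot\,;1)\cdot o$, for any smooth embedding of $M$ in a Euclidean
space. Formula (\ref{FisF}) persists in the limit. It shows that the solutions
constructed on different intervals are consistent. \BBox

The regularity of the extended frame is propagated, and it can serve as the
initial condition at any later time.

\begin{cor}\label{flow}
Let $\cF$ be the extended frame of a solution with rough data on $\R$, and put
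$\Psi_t(s)=\cF(s+t,s-t)$. Then $\Psi_t$ is locally of class $C^\alpha$ for every
$t$, and
\[
\Psi_{t+t'}(s)=\cF[\Psi_t](s+t',s-t').
\]
\end{cor}
{\bf Proof.} For smooth data, repeat the proof of (\ref{FisF}) with the line
$x-y=2t$ in place of the diagonal. Then pass to the limit by Lemma \ref{Lstab}.
\BBox

{\bf Remark.} We do not claim that the data at time $t\ne0$ form a rough path
again. Even for a flat target they are $(X(s+t),Y(s-t))$, and the mixed areas of
this path are not controlled by those of $(X,Y)$. The momentum density, however,
has a trace at every time. By (\ref{Lax}),
\[
\partial_s\big(\partial_\lambda\Psi_t\,\Psi_t^{-1}\big)\big|_{\lambda=1}
=\cF_1(P-Q)\cF_1^{-1},
\]
and the left--hand side depends continuously on $Z\in\cR^\alpha$ as an element of
$C^{\alpha-1}$.

\section{Approximation theorems for $K$--surfaces}\label{Sdisc}

Let now $M=S^n$. Choose Hermitian matrices $e_0,\ldots,e_n$ with
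$e_ie_j+e_je_i=2\delta_{ij}$, and identify a unit vector $N$ with $\sum N_je_j$.
The group $G={\rm Spin}(n+1)$ acts by conjugation, $o=e_0$, and $\fp$ is spanned
by the products $e_0e_j$, $j\ge1$. An element $\xi\in\fp$ anticommutes with $e_0$
and satisfies $\xi^2=-|\xi|^2$. The point $e^\xi e_0e^{-\xi}$ lies at the
distance $2|\xi|$ from $e_0$.

For a wave map $\phi$ with the extended frame $\cF$, put
\begin{equation}\label{Sym}
\Phi(\lambda)=\cF(\lambda)\cF(1)^{-1},\qquad
F_\lambda=-2\lambda\,\partial_\lambda\Phi\,\Phi^{-1}\quad(\lambda>0).
\end{equation}
The second expression is the Sym formula. For $n=2$ and smooth data, $F_1$ is the
$K$--surface (\ref{Lel}) with the Gauss map $\phi$, and the $F_\lambda$ form its
associated family. As in \cite{BMS}, these surfaces may have singularities. For
rough data we take (\ref{Sym}) as the definition.

\begin{dfn}
A \term{discrete wave map} is a map $N$ from a rectangle in $\mathbb Z^2$ to
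$S^n$, with all edges shorter than $\pi/2$, such that on each elementary square
\begin{equation}\label{dWM}
N+N_{12}\ \mbox{ is parallel to }\ N_1+N_2 .
\end{equation}
The subscripts denote the shifts in the two lattice directions.
\end{dfn}
The reflection in the line spanned by (\ref{dWM}) exchanges $N$ with $N_{12}$ and
$N_1$ with $N_2$. So opposite edges have equal lengths, and any three vertices of
a square determine the fourth one. For $n=2$ these are the Gauss maps of the
discrete $K$--surfaces of \cite{BP,BMS}, and for general $n$ this is the scheme
of \cite{BJ}.

To an edge $(N,N')$ of length $\delta$ we assign the matrix
\[
U(N,N';\lambda)=\frac{(1+\lambda)\one+(1-\lambda)NN'}
{2\big(\cos^2\frac\delta2+\lambda^2\sin^2\frac\delta2\big)^{1/2}} .
\]
It is holomorphic for $|\lambda|<\cot\frac\delta2$ and unitary for real
$\lambda$. Moreover,
\begin{equation}\label{Uprop}
\begin{gathered}
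U(N,N';\lambda)^{-1}=U(N',N;\lambda),\qquad U(N,N';1)=\one,\\
U(N,N';0)\,N'=N\,U(N,N';0).
\end{gathered}
\end{equation}
Consider the system
\begin{equation}\label{dLax}
\Phi^d_1=\Phi^d\,U(N,N_1;\lambda),\qquad \Phi^d_2=\Phi^d\,U(N,N_2;\lambda^{-1}).
\end{equation}
On an elementary square the denominators of opposite edges agree. Comparing the
numerators, we find that the compatibility condition is
$N(N_1+N_2)=(N_1+N_2)N_{12}$. This holds by (\ref{dWM}), since
$N(N+N_{12})=(N+N_{12})N_{12}$. Define $F^d_\lambda$ from $\Phi^d$ by the Sym
formula. The edges of $F^d_1$ are the bivectors $N\wedge N_1$ and
$-N\wedge N_2$. So for $n=2$ it is the discrete $K$--surface with the Gauss map
$N$.

The data are prescribed on a \term{staircase} $z_k=(i_k,j_k)$, $k=0,\ldots,L$,
each step of which is $(1,0)$ or $(0,1)$. They determine $N$ on the rectangle
spanned by $z_0$ and $z_L$. Alternating steps give the Cauchy problem. Vertical
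steps followed by horizontal ones give the Goursat problem, after a reflection of
the lattice. We normalize $N(z_0)=e_0$ and $\Phi^d(z_0)=\one$. Let $\delta_k$ be
the length of the $k$th edge, and define $\xi_k\in\fp$, $|\xi_k|=\delta_k/2$, by
\[
N(z_k)=g_ke_0g_k^{-1},\qquad g_k=e^{\xi_1}\cdots e^{\xi_k}.
\]
Choose nodes $0=s_0<\ldots<s_L=1$. The \term{polygon of the data} is the
piecewise linear path $Z^d=(X^d,Y^d)$ whose increment on $[s_{k-1},s_k]$ is
$(\xi_k,0)$ for a horizontal step and $(0,\xi_k)$ for a vertical one.

\begin{thm}\label{discrete}
For all $\alpha\in(0,1)$, $R>0$ and $r\ge2$ there are $\eta,C>0$ with the
following property. Let $\phi$ be the solution with data $Z\in\cR^\alpha$, and
let $N$ be a discrete wave map with the polygon $Z^d$. Assume that
$\|Z\|_\alpha,\|Z^d\|_\alpha\le R$ and $\sum\delta_k^3\le\eta$. Then for all
$k,l$,
\begin{multline}\label{derr}
|N(i_k,j_l)-\phi(s_k,s_l)|+\|\Phi^d(i_k,j_l)-\Phi(s_k,s_l)\|_{\cH_r}\\
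\le C\Big(\varrho_\alpha(Z^d,Z)+\sum_{j=1}^L\delta_j^3\Big).
\end{multline}
The same bound holds for $F^d_\lambda(i_k,j_l)-F_\lambda(s_k,s_l)$, uniformly in
$\lambda\in[2/r,r/2]$.
\end{thm}
{\bf Proof.} Take $\eta$ so small that $\cot(\delta_k/2)>2r$ for all $k$. Put
$\Psi^d(s_k)=\Phi^d(z_k)g_k$. Then $(\Psi^d)^\sharp\Psi^d=\one$. We first show
that the discrete solution is given by the same formula (\ref{dAl}) as the
continuous one.

Let $z=(i_k,j_l)$. This point is joined to $z_k$ by a vertical segment and to
$z_l$ by a horizontal one. Hence
\[
\Phi^d(z)=\Phi^d(z_k)\,V=\Phi^d(z_l)\,W,
\]
where $V$ is holomorphic for $|\lambda|>1/r$, including $\infty$, and $W$ is
holomorphic for $|\lambda|<r$. The matrix $g=V(\infty)^{-1}g_k$ is unitary and
independent of $\lambda$, and
\begin{align*}
\Psi^d(s_k)^{-1}\Phi^d(z)\,g&=g_k^{-1}Vg\in\one+\cW_-,\\
\Psi^d(s_l)^{-1}\Phi^d(z)\,g&=g_l^{-1}Wg\in\cW_+ .
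\end{align*}
By the uniqueness of $\gamma_\pm$,
\begin{equation}\label{ddAl}
\cF[\Psi^d](s_k,s_l)=\Phi^d(z)\,g .
\end{equation}
By (\ref{Uprop}), the value of this matrix at $\lambda=1$ is $g$, and
$V(\infty)N(z)=N(z_k)V(\infty)$. Thus $ge_0g^{-1}=N(z)$. We conclude that $N$ and
$\Phi^d$ are obtained from $\cF[\Psi^d]$ exactly as $\phi$ and $\Phi$ are
obtained from $\cF[\Psi]$.

It remains to compare $\Psi^d$ with $\Psi$ at the nodes. We have
\[
g_{k-1}^{-1}N(z_{k-1})N(z_k)\,g_{k-1}=e^{-2\xi_k}.
\]
So, for a horizontal step,
\begin{align*}
\Psi^d(s_{k-1})^{-1}\Psi^d(s_k)
&=\exp\Big(\arctan(\lambda\tan|\xi_k|)\frac{\xi_k}{|\xi_k|}\Big)\\
&=e^{\lambda\xi_k}(\one+E_k),\qquad \|E_k\|_{\cH_r}\le C\delta_k^3 .
\end{align*}
For a vertical step the same holds with $\lambda^{-1}$ in place of $\lambda$. Let
$\Psi'$ be the solution of (\ref{Psi}) driven by $Z^d$. Its value at $s_k$ is the
product of the factors $e^{\lambda^{\pm1}\xi_j}$, $j\le k$. Therefore
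\[
\Psi^d(s_k)\Psi'(s_k)^{-1}=
\prod_{j=1}^k\big(\one+\Psi'(s_j)E_j\Psi'(s_j)^{-1}\big).
\]
By Lemma \ref{LPsi}, $\Psi'$ and its inverse are bounded, and
$\|\Psi'-\Psi\|\le C\varrho_\alpha(Z^d,Z)$. So
$\|\Psi^d(s_k)-\Psi(s_k)\|_{\cH_r}$ is bounded by the right--hand side of
(\ref{derr}). Now (\ref{derr}) follows from (\ref{FisF}), (\ref{ddAl}) and Lemma
\ref{Lstab}, which we apply to functions on the set of nodes. The last statement
follows by the Cauchy estimate for $\partial_\lambda$. \BBox

{\bf Remark.} If $s_k=k/L$, then $\sum\delta_k^3\le CL^{1-3\alpha}$. So for
$\alpha>1/3$ the second error term tends to zero automatically. For any $\alpha$,
every $Z\in\cR^\alpha$ is a limit of polygons with $\sum\delta_k^3\to0$:
approximate $Z$ by a smooth path, and that path by a fine staircase polygon. Thus
every solution of Theorem \ref{global} with values in $S^n$ is a limit of
discrete wave maps.
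\medskip

In the setting of \cite{BMS} the edges have a length proportional to the mesh
size. Here convergence can be characterized completely.

\begin{cor}\label{iff}
Consider a sequence of discrete wave maps with $L\to\infty$, $s_k=k/L$ and
$\delta_k\le{\rm const}/L$, and with otherwise arbitrary data. Along a
subsequence, $N$, $\Phi^d$ and $F^d_\lambda$ converge uniformly, in the sense of
(\ref{derr}). The whole sequence $\Phi^d$ converges if and only if the polygons
$Z^d$ converge uniformly, that is, if their derivatives converge weakly.
\end{cor}
{\bf Proof.} The polygons are uniformly Lipschitz. So they have uniformly
convergent subsequences, and for them uniform convergence implies convergence in
$\cR^{3/4}$. Theorem \ref{discrete} gives the first statement and the sufficiency.

For the necessity, it is enough to show that $\Phi$ determines a Lipschitz path
$Z$. Write $\Psi^{(1)}$ for the value of $\Psi$ at $\lambda=1$. On the diagonal,
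\[
\Phi^{-1}\dot\Phi=\Psi^{(1)}\big((\lambda-1)\dot X+(\lambda^{-1}-1)\dot Y\big)
(\Psi^{(1)})^{-1}.
\]
This determines the conjugates of $\dot X$ and $\dot Y$ by $\Psi^{(1)}$. Their sum
is $\dot\Psi^{(1)}(\Psi^{(1)})^{-1}$, which determines $\Psi^{(1)}$, and hence
$Z$. \BBox

\section{Random data and the role of areas}\label{Srand}

The preceding theorems are deterministic. To apply them to a random path, one
only has to know that its iterated integrals converge.

\begin{cor}\label{fBM}
Let the components of $Z$ be independent fractional Brownian motions of Hurst
index $\beta>1/4$, and let $1/4<\alpha<\beta$. Let $\phi^\nu$ be the smooth wave
maps whose data are mollifications of $Z$ at scales tending to zero. For compact
$M$, they converge in probability in $C^\alpha(\Sigma_T)$, with a random $T>0$.
If $M$ is a symmetric space as in Sect.~\ref{Sglob}, they converge in probability
in $C^\alpha$ on every compact subset of the plane. The limit does not depend on
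the mollifier.
\end{cor}
{\bf Proof.} For $\beta>1/4$ the mollified paths converge in probability in
$\cR^\alpha$, on every compact interval, to a limit which does not depend on the
mollifier; see \cite{CQ} and \cite[Ch.~15]{FV}. Apply Theorems \ref{local} and
\ref{global}. \BBox

\begin{cor}\label{Donsker}
Let $\zeta_1,\zeta_2,\ldots\in\fp$ be independent, identically distributed
bounded random vectors with mean zero and unit covariance. Consider the discrete
Goursat problem with $L$ vertical steps followed by $L$ horizontal ones, with
$\xi_k=\zeta_k/\sqrt L$ and $s_k=k/2L$. Interpolate $N$ and $F^d_\lambda$
bilinearly in $(s_k,s_l)$. As $L\to\infty$, they converge in law in the uniform
topology. The limit does not depend on the distribution of $\zeta_k$, and it is
almost surely of class $C^\alpha$ for all $\alpha<1/2$.
\end{cor}
{\bf Proof.} Let $1/3<\alpha<1/2$. By \cite{BFH}, the rescaled polygon of a
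random walk with such steps converges in law in $\cR^\alpha$ to Brownian motion
with its Stratonovich iterated integrals. The two halves of $Z^d$ are independent
polygons of this kind, and concatenation is continuous by Chen's identity. So
$Z^d$ converges in law. Moreover, $\sum\delta_k^3=\cO(L^{-1/2})$. Apply the
Skorokhod representation and Theorem \ref{discrete}. \BBox

Every H\"older path underlies a rough path of any smaller exponent \cite{LV}. So
for symmetric targets, Theorem \ref{global} produces global solutions for all
H\"older data. Below the exponent $1/2$ the solution depends on the choice of the
rough path. We show this by completing the example from the introduction. It also
answers, for $\alpha<1/2$, the question of \cite{BLS} whether continuous
dependence on the data fails.

\begin{prp}\label{sharp}
Let $M=S^2$ and $\alpha<1/2$. There are smooth wave maps $\phi^\nu$ and $\phi$ on
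$[-1,1]^2$ such that the Cauchy data of $\phi^\nu$ converge to those of $\phi$ in
$C^\alpha\times C^{\alpha-1}$, while $\phi^\nu$ converges uniformly to a map
which differs from $\phi$ in every neighborhood of the origin.
\end{prp}
{\bf Proof.} Let $p_1,p_2$ be an orthonormal basis of $\fp$, and
$k=\frac12[p_1,p_2]\in\fh$. Normalize $\Psi(0)=\one$, and take
\[
Y(s)=\min(s,0)\,p_1,\qquad
X^\nu(s)=\nu^{-1/2}\big((\cos\nu s_+-1)\,p_1+\sin\nu s_+\;p_2\big),
\]
where $s_+=\max(s,0)$. Let $\phi^\nu$ have the data $(X^\nu,Y)$, and let $\phi$
have the data $(0,Y)$, so that $\phi(x,y)=e^{yp_1}\cdot o$ for $y\le0$. All these
data become smooth after a smooth increasing reparametrization of $s$ which is
flat at $0$. This change does not affect the argument.

The paths $X^\nu$ are the standard example of convergence in $\cR^\alpha$,
$\alpha<1/2$, to a rough path with zero increments and with the area $(t-s)/2$ on
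$[s,t]\subset[0,1]$; see \cite{L,FV}. Accordingly $\Psi^\nu$ converges in
$C^\alpha$ to
\[
\Psi(s)=e^{sp_1/\lambda}\quad(s\le0),\qquad \Psi(s)=e^{\lambda^2sk}\quad(s\ge0).
\]
Since $e^{sk}$ fixes $o$, the initial positions converge in $C^\alpha$ to that of
$\phi$. For $s<0$ the initial velocities of $\phi^\nu$ and $\phi$ agree. For
$s>0$ they are the $s$--derivatives of the positions. So the velocities converge
in $C^{\alpha-1}$.

By Theorem \ref{global}, $\phi^\nu$ converges uniformly to
$\phi^\infty=\cF[\Psi](\,\cdot\,;1)\cdot o$. For $y\le0\le x$ we have
$\gamma=e^{-yp_1/\lambda}e^{\lambda^2xk}$. By (\ref{gminus}), $\gamma_-$ is
smooth in $y$, and it equals $\one$ at $y=0$. Differentiating
$P_-(\gamma\gamma_-)=0$ there, we get
\[
P_-\big(e^{\lambda^2xk}\,\partial_y\gamma_--\lambda^{-1}p_1e^{\lambda^2xk}\big)=0 .
\]
The unique solution in $\cW_-$ is $\partial_y\gamma_-=p_1/\lambda$. Hence
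\[
\phi^\infty(x,y)=e^{xk}e^{yp_1}\cdot o+\cO(y^2).
\]
Since $k$ generates the rotations about $o$, this differs from $\phi(x,y)$ for
small $x>0$ and sufficiently small $y<0$. \BBox

\section{Appendix}\label{Sapp}

Throughout this section $s<t$, $\tau=(t-s)^\alpha$ and $\Gamma=\Gamma_{s,t}$. We
have $|pq|_\tau\le C|p|_\tau|q|_\tau$ and $|p|_\tau\le|p|_1$. By (\ref{Zbound}),
$|\Gamma w|_\tau\le C\tau^{|w|}$, and so $|\Gamma p|_\tau\le C|p|_\tau$.

Deconcatenation of words is multiplicative with respect to the shuffle product.
By (\ref{Chen}), so is the map $u\mapsto\mathsf Z^u_{s,t}$. Therefore
$\Gamma(u\cdot v)=\Gamma u\cdot\Gamma v$ if $|u|+|v|<m$. If $|u|+|v|\ge m$, then
$u\cdot v=0$ in $\cS(E)$, while $|\Gamma u\cdot\Gamma v|_\tau\le C\tau^m$. Thus
\begin{equation}\label{almost}
|\Gamma(pq)-\Gamma p\,\Gamma q|_\tau\le C\tau^m|p|_1|q|_1,\qquad p,q\in\cS(E).
\end{equation}

\medskip
{\bf Proof of Lemma \ref{Ltame}.} The space $\cD(E)$ is complete. For
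$p,q\in\cD(E)$,
\[
p_tq_t-\Gamma(p_sq_s)=(p_t-\Gamma p_s)\,q_t+\Gamma p_s\,(q_t-\Gamma q_s)
+\big(\Gamma p_s\,\Gamma q_s-\Gamma(p_sq_s)\big).
\]
By (\ref{almost}), this gives $\|pq\|\le C\|p\|\|q\|$.

Let $p$ be real. Evaluation at $s$ is a continuous homomorphism, so
$(e^{ip})_s=e^{ip_s}$. The element $n_s=p_s-p_s^\emptyset$ satisfies $n_s^m=0$.
Therefore
\begin{equation}\label{expo}
e^{ip_s}=e^{ip_s^\emptyset}\,\Pi(n_s),\qquad
\Pi(z)=\sum_{j<m}\frac{(iz)^j}{j!}.
\end{equation}
Since $E$ is tame, $|e^{ip_s}|_1$ is bounded by a polynomial in $\|p\|$. In the
rest of this proof, $\cO(\tau^m)$ denotes an element whose norm $|\cdot|_\tau$ is
at most $\tau^m$ times such a polynomial.

Put $q=p_t-p_s^\emptyset$. Then $\Gamma n_s=q+\cO(\tau^m)$, and
$|q|_\tau\le C\|p\|\tau$ by (\ref{Holder}). From (\ref{almost}) and (\ref{expo})
we get
\[
\Gamma e^{ip_s}=e^{ip_s^\emptyset}\,\Pi(q)+\cO(\tau^m).
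\]
On the other hand, $e^{ip_t}=e^{ip_s^\emptyset}e^{iq}$, and by Taylor's formula
\[
e^{iq}-\Pi(q)=\frac{(iq)^m}{(m-1)!}\int_0^1(1-\theta)^{m-1}e^{i\theta q}\,d\theta
=\cO(\tau^m).
\]
Here $|e^{i\theta q}|_1$ is estimated by (\ref{expo}), applied to the real
element $\theta q$. Hence $e^{ip_t}-\Gamma e^{ip_s}=\cO(\tau^m)$, and
$\|e^{ip}\|$ is bounded by a polynomial in $\|p\|$. \BBox

{\bf Proof of Lemma \ref{Lint}.} Let $(J_\mu p)^\emptyset$ be the stated
integral, let $(J_\mu p)^{w\mu}=p^w$ for $|w|<m-1$, and let all other
coefficients vanish. Put
\[
\Xi_{s,t}=\sum_{|w|<m}p^w_s\,\mathsf Z^{w\mu}_{s,t}.
\]
For $s<r<t$, Chen's identity gives
\[
\Xi_{s,r}+\Xi_{r,t}-\Xi_{s,t}=
\sum_{|w|<m}(p_r-\Gamma_{s,r}p_s)^w\,\mathsf Z^{w\mu}_{r,t}.
\]
The norm of this sum is at most $C\|p\|(t-s)^{(m+1)\alpha}$. Bisect $[s,t]$
repeatedly and add the resulting estimates. The series converges, since
$(m+1)\alpha>1$. The sums of $\Xi$ over the dyadic partitions tend to the
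integral of $p^\emptyset$, because $p^\emptyset$ is continuous and $\mathsf Z$ is
Lipschitz. Thus
\begin{equation}\label{sew}
\Big\|\int_s^tp^\emptyset\,d\mathsf Z^\mu-\Xi_{s,t}\Big\|\le C\|p\|\tau^{m+1}.
\end{equation}
In particular, the coefficients of $J_\mu p$ are bounded by $C\|p\|$.

Consider now $(J_\mu p)_t-\Gamma(J_\mu p)_s$. Its coefficient at the empty word
is the difference in (\ref{sew}) plus the terms of $\Xi_{s,t}$ with $|w|=m-1$.
Its norm is at most $C\|p\|\tau^m$. The coefficient at a word $v\mu$ is
\[
(p_t-\Gamma p_s)^v+\sum_{|u|+|v|=m-1}p_s^{uv}\,\mathsf Z^u_{s,t},
\]
and its norm is at most $C\|p\|\tau^{m-|v\mu|}$. The remaining coefficients
vanish. Hence $\|J_\mu p\|\le C\|p\|$. \BBox

{\bf Proof of Lemma \ref{Ltrace}.} Regard $p\in\cB$ as a function
$\mathbf p(x,y)$ with values in $\cS(\K)\otimes_\K\cS(\K)$, the first factor
being the inner one. On this space define $|\cdot|_\tau$ with the weights
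$\tau^{|u|+|v|}$ at $u\otimes v$. Let $\pi(u\otimes v)=u\cdot v$, and put
\[
(\Delta p)_s=\pi\,\mathbf p(s,s).
\]
The value of $\Delta p$ at $s$ is $p(s,s)$, and $|(\Delta p)_s|_1\le C\|p\|$. The
definition of the outer norm, and then that of the inner norm, give
\begin{align*}
|\mathbf p(t,t)-(1\otimes\Gamma)\,\mathbf p(t,s)|_\tau&\le C\|p\|\tau^m,\\
|\mathbf p(t,s)-(\Gamma\otimes1)\,\mathbf p(s,s)|_\tau&\le C\|p\|\tau^m .
\end{align*}
The maps $1\otimes\Gamma$ and $\pi$ are bounded in the norms $|\cdot|_\tau$.
Therefore
\[
|\pi\,\mathbf p(t,t)-\pi(\Gamma\otimes\Gamma)\,\mathbf p(s,s)|_\tau
\le C\|p\|\tau^m .
\]
By (\ref{almost}), we may replace $\pi(\Gamma\otimes\Gamma)$ by $\Gamma\pi$ with
an error of the same order. Hence $\|\Delta p\|\le C\|p\|$. \BBox

\begin{thebibliography}{MNT}\small

\bibitem[BMS]{BMS} A.I.~Bobenko, D.~Matthes, Yu.B.~Suris. Nonlinear hyperbolic
equations in surface theory: integrable discretizations and approximation
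results. Preprint, 2002; {\it St.~Petersburg Math.~J.} 17 (2006).

\bibitem[BP]{BP} A.I.~Bobenko, U.~Pinkall. Discrete surfaces with constant
negative Gaussian curvature and the Hirota equation. {\it J.~Differential Geom.}
43 (1996).

\bibitem[Br]{Br} D.~Brander. Loop group decompositions in almost split real forms
and applications to soliton theory and geometry. {\it J.~Geom. Phys.} 58 (2008).

\bibitem[BFH]{BFH} E.~Breuillard, P.~Friz, M.~Huesmann. From random walks to
rough paths. {\it Proc. Amer. Math. Soc.} 137 (2009).

\bibitem[B]{B} B.~Bringmann. Invariant Gibbs measures for $(1+1)$--dimensional
wave maps into Lie groups. arXiv:2309.06261.

\bibitem[BLS]{BLS} B.~Bringmann, J.~L\"uhrmann, G.~Staffilani. The wave maps
equation and Brownian paths. {\it Comm. Math. Phys.} 405 (2024);
arXiv:2111.07381.

\bibitem[BJ]{BJ} Z.~Brze\'zniak, J.~Jendrej. Statistical mechanics of the wave
maps equation in dimension $1+1$. arXiv:2206.13605.

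\bibitem[CP]{CP} T.~Cass, J.~Pei. A Fubini type theorem for rough integration.
{\it Rev. Mat. Iberoam.} 39 (2023).

\bibitem[CG]{CG} K.~Chouk, M.~Gubinelli. Rough sheets. arXiv:1406.7748.

\bibitem[CQ]{CQ} L.~Coutin, Z.~Qian. Stochastic analysis, rough path analysis and
fractional Brownian motions. {\it Probab. Theory Related Fields} 122 (2002).

\bibitem[FV]{FV} P.~Friz, N.~Victoir. {\it Multidimensional stochastic processes
as rough paths.} Cambridge Univ. Press, 2010.

\bibitem[GH]{GH} A.~Gerasimovi\v cs, M.~Hairer. H\"ormander's theorem for
semilinear SPDEs. {\it Electron. J.~Probab.} 24 (2019).

\bibitem[GF]{GF} I.C.~Gohberg, I.A.~Fel'dman. {\it Convolution equations and
projection methods for their solution.} Amer. Math. Soc., 1974.

\bibitem[Gu]{Gu} C.-H.~Gu. On the Cauchy problem for harmonic maps defined on
two--dimensional Minkowski space. {\it Comm. Pure Appl. Math.} 33 (1980).

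\bibitem[Gub]{Gub} M.~Gubinelli. Controlling rough paths. {\it J.~Funct. Anal.}
216 (2004).

\bibitem[H]{H} M.~Hairer. A theory of regularity structures. {\it Invent. Math.}
198 (2014).

\bibitem[KT]{KT} M.~Keel, T.~Tao. Local and global well--posedness of wave maps
on $\R^{1+1}$ for rough data. {\it Internat. Math. Res. Notices} (1998), no.~21.

\bibitem[Ko]{Ko} S.-P.~Kobayashi. Nonlinear d'Alembert formula for discrete
pseudospherical surfaces. {\it J.~Geom. Phys.} 119 (2017).

\bibitem[Kr]{Kr} I.M.~Krichever. An analogue of d'Alembert's formula for the
equations of the principal chiral field and for the sine--Gordon equation.
{\it Soviet Math. Dokl.} 22 (1980).

\bibitem[L]{L} T.~Lyons. Differential equations driven by rough signals.
{\it Rev. Mat. Iberoam.} 14 (1998).

\bibitem[LV]{LV} T.~Lyons, N.~Victoir. An extension theorem to rough paths.
{\it Ann. Inst. H.~Poincar\'e Anal. Non Lin\'eaire} 24 (2007).

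\bibitem[MNT]{MNT} S.~Machihara, K.~Nakanishi, K.~Tsugawa. Well--posedness for
nonlinear Dirac equations in one dimension. {\it Kyoto J.~Math.} 50 (2010).

\bibitem[N]{N} J.R.~Norris. Twisted sheets. {\it J.~Funct. Anal.} 132 (1995).

\bibitem[P]{P} K.~Pohlmeyer. Integrable Hamiltonian systems and interactions
through quadratic constraints. {\it Comm. Math. Phys.} 46 (1976).

\bibitem[S]{S} C.~Salvi, T.~Cass, J.~Foster, T.~Lyons, W.~Yang. The signature
kernel is the solution of a Goursat PDE. {\it SIAM J.~Math. Data Sci.} 3 (2021).

\bibitem[TU]{TU} C.-L.~Terng, K.~Uhlenbeck. $1+1$ wave maps into symmetric
spaces. {\it Comm. Anal. Geom.} 12 (2004).

\bibitem[To]{To} M.~Toda. Weierstrass--type representation of weakly regular
pseudospherical surfaces in Euclidean space. {\it Balkan J.~Geom. Appl.} 7
(2002).

\bibitem[Z]{Z} X.~Zhou. The Riemann--Hilbert problem and inverse scattering.
{\it SIAM J.~Math. Anal.} 20 (1989).

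\end{thebibliography}
\end{document}
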